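\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\ran}{ran}

\begin{document}
\title{Harmonic superforms and the K\"ahler identities\\ on tropical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tropical manifolds branch along faces of every codimension, and the resulting corner singularities stand in the way of a Hodge theory based on the Laplacian. We establish such a theory in all dimensions. On a compact tropical manifold with an arbitrary K\"ahler form, the weak and strong extensions of the differential on superforms coincide, the Laplacian has discrete spectrum, and each tropical cohomology class contains exactly one harmonic form. The main result is that the K\"ahler identities hold as identities of closed operators. In particular, the Laplacians of $d'$ and $d''$ are the same self-adjoint operator. This is so even though forms of finite energy need not be of class $H^1$ on the facets. As an application, we determine the first eigenvalue of the Hodge Laplacian on exact forms of each degree on the Bergman complex of a matroid. It equals that of the round sphere, and its multiplicity is a coefficient of the reduced characteristic polynomial.
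\end{abstract}

\section{Introduction}

Tropical manifolds are polyhedral spaces modeled on Bergman fans of matroids. Their cohomology \cite{IKMZ} is computed by the superforms of Lagerberg \cite{La,CLD,JSS}, whose differentials $d'$ and $d''$ play the roles of $\partial$ and $\bar\partial$. In complex geometry, the next step is to choose a K\"ahler metric and study the Laplacian. This produces canonical representatives of cohomology classes, Green operators, and spectral invariants.

A tropical version of this theory has to meet three requirements. First, the transmission conditions between the facets must determine a self-adjoint Laplacian with discrete spectrum. Second, its kernel must be the tropical cohomology. Third, the K\"ahler identities must hold. On the interior of a facet these identities are classical. The difficulty is that $d'$ and $d''$ select their own singular solutions at faces of codimension two and higher, so that their Laplacians could have different domains.

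On the level of cohomology, much is known. Adiprasito, Huh, and Katz \cite{AHK} proved the Hodge--Riemann relations for Chow rings of matroids. Amini and Piquerez \cite{AP1,AP2} identified these rings with tropical cohomology rings. They also proved hard Lefschetz, the Hodge--Riemann relations, and the monodromy-weight property for smooth projective tropical varieties. These arguments are algebraic and do not involve a Laplacian on superforms.

On the analytic side, Eliyashev \cite{El} constructed a self-adjoint Laplacian and proved the Hodge theorem for tropical curves, where there are no corners. The preprint of Mikami \cite{Mi} pursues the same goal in arbitrary dimension. It defines the star operator and the Laplacian facet by facet, couples the facets by boundary conditions, and works with a Gaffney--G\aa rding inequality. An inequality of this type controls first derivatives on each facet. We show in Subsection~\ref{sub:example} that no such control holds on the full energy space, already for the standard tropical plane. To our knowledge, the three requirements have not been established in the presence of these singularities, and we use no result of \cite{Mi}.

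We prove that all three requirements are met on every compact tropical manifold and for every K\"ahler form (Theorems~\ref{thm:hodge} and~\ref{thm:kahler}). Both proofs pass through the faces in order of increasing codimension. For the Hodge theorem we adapt Cheeger's analysis of cones \cite{Ch1}. For the K\"ahler identities we must compare two domains, as Cheeger did for complex cones \cite{Ch2}. In the tropical case, separation of variables leaves one critical bidegree at each face of even codimension. We show that a failure in this bidegree would contradict the Hodge--Riemann relations of the local matroid. A continuity argument on exact forms then transfers the result from flat metrics to arbitrary K\"ahler forms.

The K\"ahler identities have a consequence that can be stated without superforms. For any Euclidean metric, the Bergman complex of a matroid satisfies the eigenvalue bound of Gallot and Meyer \cite{GM} with equality, and the multiplicities recover the characteristic polynomial (Theorem~\ref{thm:spectrum}).

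Section~\ref{sec:formulation} fixes the setting and lists the results on matroids that we need. The Hodge theorem is proved in Section~\ref{sec:wellposed} and the K\"ahler identities in Section~\ref{sec:kahler}. Section~\ref{sec:applications} contains the eigenvalue theorem and the singular example.

\section{Problem Formulation}\label{sec:formulation}

We begin with the local models and the smooth forms on them. We then define the weak differentials and collect the combinatorial input. All forms have real coefficients.

\subsection{Geometric Setting}

A fan $\Sigma$ is \emph{matroidal} if it is a finite product of Bergman fans of loopless matroids, each subdivided by flags of flats. Such a fan is unimodular, balanced with all weights equal to one, and contained in a product of permutohedral fans. Its star fans $\Sigma^\tau$ are again matroidal \cite{AHK}.

Let $\T=[-\infty,\infty)$. A \emph{model} of dimension $n$ is a space
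\[
\T^l\times\R^m\times|\Sigma|,\qquad n=l+m+c,\quad c=\dim\Sigma,
\]
with $\Sigma$ matroidal. We write $x$ for the coordinates on $\T^l$ and $y$ for the remaining ambient coordinates, and we put $z=(x,y)$ and $t_j=e^{x_j}$. The \emph{origin} is the point $t=0$, $y=0$.

A \emph{tropical manifold} $X$ is a Hausdorff space with charts in such models and integral affine transition maps \cite{JSS}. Each point is the origin of some model. Its \emph{depth} is the least possible value of $c$. We denote by $X^{\rm reg}$ the dense open set on which $X$ is an affine manifold.

\subsection{Superforms and K\"ahler Forms}

A superform of type $(p,q)$ is an expression $\sum f_{IK}\,d'z_I\wedge d''z_K$ with $|I|=p$ and $|K|=q$, in which all $d'z_i$ and $d''z_i$ anticommute. Its degree is $p+q$. The differentials are $d'=\sum d'z_i\wedge\partial_{z_i}$ and $d''=\sum d''z_i\wedge\partial_{z_i}$.

We call a form \emph{smooth} if each $f_{IK}$ is a smooth function of $(t,y)$ times the product of the $t_j$ with $j\le l$ and $j\in I\cup K$. These are the forms that correspond to smooth torus-invariant complex forms, cf.\ \cite{BGJK}. The condition is preserved by the transition maps, which near an origin have the form $(x,y)\mapsto(x+Ay+a,By)$ up to a permutation of the $x_j$. Let $\cA$ be the space of forms on $X^{\rm reg}$ that are restrictions of smooth forms near each point of $X$. It contains the forms of \cite{JSS} and admits partitions of unity.

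On a facet with integral coordinates $z$, the integral of $f\prod_i d'z_i\wedge d''z_i$ is $\int f\,dz$. For compactly supported smooth $\eta$ we have $\int d'\eta=\int d''\eta=0$. Indeed, the boundary terms cancel by balancing \cite{JSS}, and there are none at infinity because of the factors $t_j$.

Let $J$ be the algebra automorphism and $N$ the derivation defined by
\[
Jd'z_i=d''z_i,\quad Jd''z_i=-d'z_i,\qquad Nd'z_i=d''z_i,\quad Nd''z_i=0.
\]
Both are linear over functions and preserve $\cA$. They satisfy $Jd'=d''J$, $Jd''=-d'J$, $[N,d']=d''$, and $[N,d'']=0$.

The standard form on a model is $\omega_e=d'd''(\sum t_j+|y|^2/2)$. A \emph{K\"ahler form} on $X$ is a form $\omega$ that is locally $d'd''\rho$ with $\rho$ smooth, and that is locally bounded below on the facets by a positive multiple of $\omega_e$. Every curve has a K\"ahler form, and so does every integral affine manifold with a Hessian metric. Further examples arise from products and by restricting invariant K\"ahler forms of toric manifolds.

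On a facet, write $\omega=\sum g_{ij}\,d'z_i\wedge d''z_j$. We give both families $d'z_i$ and $d''z_i$ the Gram matrix $g^{-1}$ and make them orthogonal to each other. With the volume form $\omega^n/n!$, this defines the Hodge star $\star$ and the space $L^2$, with inner product $(\alpha,\beta)=\int\alpha\wedge\star\beta$. The norms of any two K\"ahler forms are locally equivalent.

Let $L=\omega\wedge{}$ and let $\Lambda$ be its pointwise adjoint. A form is \emph{primitive} if $\Lambda\alpha=0$. For primitive $\alpha$ of degree $k$ we have $\Lambda L\alpha=(n-k)\alpha$ and Weil's formula
\begin{equation}\label{weil}
\star L^j\alpha=\epsilon_k\,\frac{j!}{(n-k-j)!}\,L^{n-k-j}J\alpha,\qquad \epsilon_k=(-1)^{k(k-1)/2}.
\end{equation}
Put $\delta'=-\star d'\star$ and $D'=d'+\delta'$, and define $\delta''$ and $D''$ in the same way. On $X^{\rm reg}$, superforms are locally the torus-invariant forms of a complex K\"ahler manifold. The classical identities \cite{De} therefore hold for distributions on $X^{\rm reg}$:
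\begin{equation}\label{formal}
[\Lambda,d'']=\delta',\quad [\Lambda,d']=-\delta'',\quad D'D''+D''D'=0,\quad (D')^2=(D'')^2.
\end{equation}
The differential operator $(D'')^2$ commutes with $L$, $\Lambda$, and $J$. It also commutes with $N$, since $N^*=-JNJ^{-1}$ gives $[N,\delta'']=-\delta'$.

\subsection{Weak Formulation}

For $\alpha,\beta\in L^2$ with $\alpha$ of degree $k$, we write $\alpha\in\Dom d''$ and $d''\alpha=\beta$ if
\begin{equation}\label{weak}
\int\beta\wedge\phi=(-1)^{k+1}\int\alpha\wedge d''\phi
\end{equation}
for all smooth $\phi$ of compact support. The operator $d'$ is defined likewise. The test forms need not vanish near the singular faces. At a face of codimension one, \eqref{weak} thus imposes continuity on functions and balance of the normal fluxes on $(1,0)$-forms.

On a compact manifold, these closed operators do not depend on $\omega$, and $L$ preserves their domains. We set $\Dom\delta''=\star\Dom d''$ and $\Dom\delta'=\star\Dom d'$. The energy spaces are
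\[
V'=\Dom d'\cap\Dom\delta',\qquad V''=\Dom d''\cap\Dom\delta'',
\]
with their graph norms. They are exchanged by $J$ and are stable under multiplication by smooth functions. We regard $D'$ and $D''$ as operators on these domains, and we put $\Delta'=(D')^2$ and $\Delta''=(D'')^2$.

\subsection{Input from Matroid Theory}

Let $\cF^p$ be the sheaf whose stalk at the origin of a model consists of the restrictions of constant $p$-forms in the $d'y_i$. The tropical cohomology is $H^{p,q}(X)=H^q(X,\cF^p)$, see \cite{JSS}.

Let $\Sigma$ be matroidal of dimension $c$, and let $Y$ be the closure of $|\Sigma|$ in the tropical toric variety of $\Sigma$. Then $Y$ is a compact tropical manifold, covered by the charts $\T^{\dim\tau}\times|\Sigma^\tau|$. All its points except $0$ have depth less than $c$. Invariant Hermitian line bundles on the ambient product of permutohedral varieties give smooth curvature forms on $Y$. An ample bundle gives a K\"ahler form. Let $\cC\subset\cA$ be the algebra generated by these curvature forms. Its elements are $J$-invariant, $d'$-closed, and $d''$-closed. We use the following facts.

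\begin{itemize}
\item[(M1)] If $c\ge2$, then $H^q(|\Sigma|\setminus\{0\},\cF^p)$ equals the stalk $\cF^p(0)$ for $q=0$ and vanishes for $0<q<c-1$.
\item[(M2)] We have $H^{p,q}(Y)=0$ for $p\ne q$, and each class in $H^{p,p}(Y)$ is represented by a form in $\cC$.
\item[(M3)] Let $c$ be even and let $\ell$ be an ample class. If $a\in H^{c/2,c/2}(Y)$ and $\ell a=0$, then $(-1)^{c/2}\int_Y a^2\ge0$.
\end{itemize}

For (M1), the sheaves $\cF^p$ have no higher cohomology on the cone $|\Sigma|$. Poincar\'e duality \cite[Theorem 2]{JSS} then gives $H^q_c(|\Sigma|,\cF^p)=0$ for $q<c$. On a cone this group is the cohomology with support at the vertex, and the long exact sequence gives (M1). Statement (M2) holds because the cohomology ring of $Y$ is the Chow ring of $\Sigma$, which is generated by toric divisors \cite[Theorems 1.2 and 1.3]{AP2}. Under this isomorphism, (M3) is the Hodge--Riemann relation in the middle degree \cite{AHK,AP1}.

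\section{Well-posedness}\label{sec:wellposed}

This section concerns $d''$ alone. We first treat the cone over an abstract complex, and then use it to pass from one depth to the next.

A Hilbert complex $(H,\partial)$ is called \emph{discrete} if $\Dom\partial\cap\Dom\partial^*$ embeds compactly in $H$. In that case $\partial$ has closed range, the cohomology is represented by harmonic elements, and $\partial h+h\partial=1-\pi$ with $h$ compact and $\pi$ the harmonic projection. Tensor products of discrete complexes are discrete and satisfy the K\"unneth formula \cite{BL}.

\subsection{Complexes on Cones}

Let $c\ge2$, and let $(H,\partial)$ be a discrete complex in degrees $0,\dots,c-1$ with no cohomology in degree $(c-1)/2$. A $q$-form on the cone of radius $R\le\infty$ is an expression $\alpha=u(r)+dr\wedge v(r)$ with $u(r)\in H^q$ and $v(r)\in H^{q-1}$. We set
\[
\|\alpha\|^2=\int_0^R\big(r^{c-1-2q}\|u\|^2+r^{c+1-2q}\|v\|^2\big)\,dr,\qquad d\alpha=\partial u+dr\wedge(u_r-\partial v),
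\]
and write $\delta$ for the formal adjoint. The maximal extensions $d_{\max}$ and $\delta_{\max}$ act on each coefficient of the eigenform expansion in the sense of distributions. The operator $d_{\min}$ is the closure of $d$ on finite expansions with smooth coefficients that vanish near $r=0$ and have bounded support.

A \emph{homogeneous field of order $s$} is a nonzero $q$-form
\[
r^{s-c/2+q}\big(u+r^{-1}dr\wedge v\big),\qquad u\in H^q,\quad v\in H^{q-1},
\]
that is annihilated by $d$ and $\delta$. Its pointwise size is $r^{s-c/2}$, so it is square integrable near $r=0$ if and only if $s>0$. Let $\chi(r)$ be a cutoff function equal to one near $r=0$.

\begin{lemma}[Cones]\label{lem:cone}
The following statements hold.
\begin{itemize}
\item[(a)] A homogeneous field of degree $q$ has $|s|\ge|q-c/2|$. If $s=c/2-q>0$, then $H$ has cohomology in degree $q$. For $s>|q-c/2|$, the fields of order $s$ span a space isomorphic to that of the exact eigenforms in $H^q$ with Laplace eigenvalue $s^2-(q-c/2)^2$.
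\item[(b)] Let $R=\infty$. Each $q$-form in $\Dom d_{\max}\cap\Dom\delta_{\max}$ can be written as $\alpha_0+\chi w$. Here $\alpha_0$ is a limit in the graph norm of forms vanishing near $r=0$, and $w$ is a finite sum of homogeneous fields of degree $q$ with $|q-c/2|<s<1$.
\item[(c)] We have $d_{\min}=d_{\max}$. For $R<\infty$ the cone complex is discrete. Its cohomology is that of $H$ in degrees $q<c/2$ and is zero in the other degrees.
\end{itemize}
\end{lemma}

\begin{proof}
We use the normal form of \cite{BS}. Let $\kappa$ act on $H^k$ as multiplication by $\kappa_k=(c-1)/2-k$. The map $(u,v)\mapsto(r^\kappa u,r^\kappa v)$ is unitary onto $L^2((0,R);H\oplus H)$. In the new variables,
\[
d(u,v)=\big(r^{-1}\partial u,\ u_r-r^{-1}(\kappa u+\partial v)\big),\qquad D:=d+\delta=\Gamma(\partial_r-r^{-1}A),
\]
where
\[
\Gamma(u,v)=(-v,u),\qquad A(u,v)=\big(\kappa u+(\partial+\partial^*)v,\ (\partial+\partial^*)u-\kappa v\big).
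\]
The self-adjoint operator $A$ anticommutes with $\Gamma$.

The space $H$ has an orthonormal basis consisting of harmonic forms and of pairs $\phi\in H^{q-1}$, $\psi\in H^q$ with $\partial\phi=\sqrt\mu\,\psi$, $\partial^*\psi=\sqrt\mu\,\phi$, and $\mu>0$. Each harmonic form and each pair defines an orthogonal summand of the cone complex, which we call a block.

For a harmonic $\phi\in H^k$, the vectors $(\phi,0)$ and $(0,\phi)$ have $A$-eigenvalues $\kappa_k$ and $-\kappa_k$. For a pair, put $\nu=(\mu+(q-c/2)^2)^{1/2}$. On the span of $(\psi,0)$ and $(0,\phi)$, which has pure degree $q$, the eigenvalues are $-\frac12\pm\nu$. On the span of $(\phi,0)$ and $(0,\psi)$ they are $\frac12\pm\nu$. The latter eigenvectors have nonzero components in both degrees $q-1$ and $q+1$, and we call them mixed. The homogeneous fields of order $s$ are the forms $r^{s-1/2}e$, where $e$ has pure degree and $Ae=(s-\frac12)e$. This proves (a).

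Let $R=\infty$. The operator $D$ is a direct sum of $2\times2$ Dirac systems, one for each pair of eigenvalues $\pm\lambda$. Such a system is in the limit point case at infinity, and also at zero unless $|\lambda|<\frac12$. Hence $\Dom D_{\max}/\Dom D_{\min}$ has as a basis the forms $\chi r^\lambda e$, where $e$ runs through the basis eigenvectors with $|\lambda|<\frac12$.

Harmonic blocks do not contribute, by the assumption on $H$. Each of the finitely many pairs with $\nu<1$ contributes one pure solution with $\lambda=\nu-\frac12$ and one mixed solution with $\lambda=\frac12-\nu$. The space $W=\Dom d_{\max}\cap\Dom\delta_{\max}$ contains the pure solutions. It also contains $\Dom D_{\min}$, which is graded, because $\|D\alpha\|^2=\|d\alpha\|^2+\|\delta\alpha\|^2$ on test forms. No nontrivial combination of mixed solutions lies in $W$, since $r^{-1}\partial u$ would have size $r^{-1/2-\nu}$ in one block. This proves (b).

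It also shows that $W/\Dom D_{\min}$ has half the dimension of $\Dom D_{\max}/\Dom D_{\min}$. Both $d_{\min}+d_{\min}^*$ and $d_{\max}+d_{\max}^*$ are self-adjoint extensions of $D_{\min}$ with domain contained in $W$. Both domains therefore equal $W$. Thus $W$ is a core for $d_{\min}$ and for $d_{\max}$, and these operators agree. For $R<\infty$ the same conclusion follows by cutting off, since smooth coefficients are dense in each block away from $r=0$.

Finally, let $R<\infty$. Up to a multiple of $r^\lambda$, the solution of $f_r-\lambda f/r=g$ is
\[
\int_0^r(r/\varrho)^\lambda g(\varrho)\,d\varrho\quad(\lambda<\tfrac12),\qquad -\int_r^R(r/\varrho)^\lambda g(\varrho)\,d\varrho\quad(\lambda\ge\tfrac12).
\]
Both operators are Hilbert--Schmidt, so each block is discrete. The block of a pair has the contracting homotopy $(u,v)\mapsto r\mu^{-1}(\partial^*u,-\partial^*v)$, of norm at most $R\mu^{-1/2}$. These blocks are thus acyclic, and their lowest eigenvalues tend to infinity. On a harmonic block, $u\mapsto u_r-\kappa_ku/r$ is onto. Its null solution $r^{\kappa_k}$ is square integrable exactly when $k<c/2$. This completes (c).
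\end{proof}

\subsection{The Hodge Theorem}

A \emph{box} in a model is a product $\{t_j<R\}\times(-R,R)^m\times\{r<R\}$, where $r$ is the Euclidean norm on $|\Sigma|$. We equip it with $\omega_e$ and the weak differential \eqref{weak}, and we consider the following property.

\begin{itemize}
\item[(P)] Restrictions of smooth forms on the model are dense in $\Dom d''$. For each $p$, the complex of $(p,\bullet)$-forms is discrete, and its only cohomology is the stalk of $\cF^p$ at the origin, in degree $q=0$.
\end{itemize}

\begin{lemma}[Patching]\label{lem:patch}
Let $X$ be compact, and suppose that each point has a neighborhood basis of boxes with property (P). Then $\cA$ is dense in $\Dom d''$, the complex is discrete, and its cohomology is $H^{p,q}(X)$. The same holds for a complex on a compact space that is locally a finite direct sum of such complexes.
\end{lemma}

\begin{proof}
Take a finite cover by boxes and a subordinate partition of unity $\chi_i$. Density follows by approximating each $\chi_i\alpha$. With the compact homotopies $h_i$ and harmonic projections $\pi_i$ of the boxes, the operator $h=\sum\chi_ih_i$ satisfies
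\[
d''h+hd''=1-K,\qquad K=\sum(\chi_i\pi_i-d''\chi_i\wedge h_i).
\]
Both $h$ and $K$ are compact. For $\alpha\in\Dom d''\cap\Dom(d'')^*$ we obtain
\[
\|\alpha\|^2=(h\alpha,(d'')^*\alpha)+(hd''\alpha,\alpha)+(K\alpha,\alpha).
\]
A weakly null sequence in the graph norm therefore converges to zero in $L^2$, so the complex is discrete. By (P), the sheaves of forms $\alpha$ with $\alpha$ and $d''\alpha$ locally in $L^2$ form a fine resolution of $\cF^p$. This identifies the cohomology. The argument applies unchanged to local direct sums.
\end{proof}

\begin{lemma}[Local Complexes]\label{lem:local}
Every box has property (P). For $c\ge2$, the weak complex on $|\Sigma|\cap\{r<R\}$ is the cone complex of Lemma~\ref{lem:cone} over the link $S=|\Sigma|\cap\{r=1\}$.
\end{lemma}

\begin{proof}
Property (P) passes to products. Indeed, on each factor the stars of compactly supported smooth forms are a core for $(d'')^*$, by \eqref{weak}. Their products are then a core for the adjoint of the tensor product differential, as one sees by expanding in eigenforms. The weak domain on the product is therefore contained in the domain of the tensor product. Products of smooth forms are dense in the latter, so the two domains agree. It remains to treat the individual factors, and the interval is standard.

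For the factor $\T$, the squared graph norms of a function $u$ and of a form $u\,d'x$ are
\[
\int_0^R(u^2+t\,u_t^2)\,dt\qquad\text{and}\qquad\int_0^R(t^{-1}u^2+u_t^2)\,dt.
\]
Smooth coefficients vanishing near $t=0$ are dense in both spaces. In the first case this follows by truncation and a logarithmic cutoff. In the second it holds because $u\in H^1$ and $u(0)=0$. Integration from $R$, respectively from $0$, is a Hilbert--Schmidt right inverse of the differential. The only cohomology is given by the constant functions.

For the fan we use induction on $c$. If $c=1$, the only relation among the primitive ray generators is that their sum vanishes. By \eqref{weak}, the domain consists of coefficients of class $H^1$ on each ray, whose values at the vertex agree when $p=0$ and sum to zero when $p=1$. After subtracting a constant form, these values are zero. Property (P) follows.

Let $c\ge2$ and fix $p$. A $(p,q)$-form on a facet $\sigma$ is an ordinary $q$-form with values in $\bigwedge^p(\operatorname{span}\sigma)^*$, and $d''$ is the exterior derivative up to sign. Let $(H,\partial)$ be the weak complex of such vector-valued forms on $S$. It is defined by testing against the smooth forms belonging to $c-p$.

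Near a point of $S$ in the relative interior of a cone $\tau$, the fan is $\R^{\dim\tau}\times|\Sigma^\tau|$. Choose a linear coordinate $\xi$ on the first factor that equals one at this point. Radial projection identifies $S$ locally with the slice $\{\xi=1\}\cong\R^{\dim\tau-1}\times|\Sigma^\tau|$. By separating the terms that contain $d'\xi$, we see that $(H,\partial)$ is locally the sum of the $(p,\bullet)$- and $(p-1,\bullet)$-complexes of this model, with equivalent norms.

The induction hypothesis and Lemma~\ref{lem:patch} now show that $(H,\partial)$ is discrete, that smooth forms are dense in its domain, and that its cohomology is $H^q(|\Sigma|\setminus\{0\},\cF^p)$. By (M1), Lemma~\ref{lem:cone} applies. In polar coordinates we have
\[
d_{\min}\ \subset\ \text{closure of $d''$ on smooth forms}\ \subset\ \text{weak }d''\ \subset\ d_{\max}.
\]
The first inclusion uses density of smooth forms on $S$ for $p$, and the last uses it for $c-p$. By Lemma~\ref{lem:cone}(c), all four operators agree and the complex is discrete. Since $c/2\le c-1$, (M1) leaves only $\cF^p(0)$ in the cohomology.
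\end{proof}

\begin{theorem}[Hodge Theorem]\label{thm:hodge}
Let $X$ be a compact tropical manifold with a K\"ahler form. Then $\cA$ is dense in $\Dom d''$, formula \eqref{weak} holds for all $\alpha,\phi\in\Dom d''$, and $\delta''=(d'')^*$. The operators $D''$ and $\Delta''$ are self-adjoint with compact resolvent, and
\[
L^2=\ker\Delta''\oplus\ran d''\oplus\ran\delta'',\qquad (\ker\Delta'')^{p,q}\cong H^{p,q}(X).
\]
The same statements hold for $d'$, with $p$ and $q$ exchanged.
\end{theorem}

\begin{proof}
Lemmas~\ref{lem:patch} and~\ref{lem:local} give density, discreteness, and the cohomology. By \eqref{weak}, the adjoint $(d'')^*$ is the closure of $\delta''$ on $\star\cA$. By density, this closure is $\delta''$. The remaining assertions hold for every discrete Hilbert complex, and conjugation by $J$ gives those for $d'$.
\end{proof}

\section{The K\"ahler Identities}\label{sec:kahler}

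We first reduce the K\"ahler identities to the existence of one second derivative of one eigenform. Next, we show that their validity does not depend on the K\"ahler form. The remaining case, that of a flat vertex, is then settled with Lemma~\ref{lem:cone} and (M3). Throughout this section, $X$ is compact.

\subsection{A Criterion}

For forms of degree $k\le n$ we use the symmetric bilinear form
\[
Q(\alpha,\beta)=\epsilon_k\int\alpha\wedge J\beta\wedge\omega^{n-k},\qquad Q(\alpha)=Q(\alpha,\alpha).
\]
The Lefschetz decomposition is $Q$-orthogonal, and $Q(\alpha)=(n-k)!\,\|\alpha\|^2$ for primitive $\alpha$. From \eqref{weil} and \eqref{formal} we obtain
\begin{equation}\label{prim}
\alpha\in\Dom d'\text{ primitive}\quad\Longrightarrow\quad\alpha\in\Dom\delta''\ \text{ and }\ \delta''\alpha=-\Lambda d'\alpha.
\end{equation}
A primitive form of degree $n$ satisfies $\star\alpha=\pm J\alpha$. It therefore lies in $\Dom d'$ if and only if it lies in $\Dom\delta''$.

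A subspace of $\Dom d'\cap\Dom d''$ is \emph{admissible} if it is finite-dimensional, bigraded, and invariant under $d'$, $d''$, $L$, $\Lambda$, and $J$. By \eqref{weil} it is also invariant under $\star$, and hence under $\delta'$ and $\delta''$. The identities \eqref{formal} hold on it. Finite sums of admissible subspaces are admissible.

We call $(X,\omega)$ \emph{regular} if the admissible subspaces span a dense subspace of $L^2$. In that case $\Delta'$ and $\Delta''$ have a common orthonormal basis of eigenforms with equal eigenvalues. Hence $\Delta'=\Delta''$, $V'=V''$, and each eigenspace is admissible.

In general, let $\cN$ be the orthogonal complement of all admissible subspaces, and let $\Pi$ be the orthogonal projection onto $\cN$. The projection onto an admissible subspace commutes with the bigrading and with $d',d'',\delta',\delta'',L,\Lambda,J,\star$. Taking a strong limit shows that the same is true of $\Pi$. Thus $\Pi\cA$ is invariant under $d'$, $d''$, $L$, and $J$, and it is a core for both differentials on $\cN$.

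For $\phi,\psi\in\Pi\cA$, integration by parts and $d'd''=-d''d'$ give $\int d'\phi\wedge d''\psi=-\int d''\phi\wedge d'\psi$. With $\psi=L^{n-k-1}J\phi$, this reads
\begin{equation}\label{stokes}
Q(d'\phi)=Q(d''\phi)\qquad\text{for }\phi\in\Pi\cA\text{ of degree }k\le n-1.
\end{equation}

\begin{lemma}[Lowest Degree]\label{lem:lowest}
Suppose that $\cN\ne0$, and let $k$ be the least degree with $\cN^k\ne0$. Then $\cN^k$ and $\cN^{k+1}$ consist of primitive forms, and $\Delta'=\Delta''$ on $\cN^k$. Let $f\in\cN^k$ be a nonzero eigenform of pure type, with eigenvalue $\lambda$. Then the following hold.
\begin{itemize}
\item[(a)] We have $d''f\notin\Dom d'$. Consequently $\lambda>0$ and $k\le n-2$.
\item[(b)] There is no $g\in\cN^k\cap\Dom d''$ with $d''g\in\Dom d'$ and $\Lambda d'd''g=f$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\cN$ is $\star$-invariant, we have $k\le n$. By minimality, $\Lambda$ vanishes on $\cN^k$ and $\cN^{k+1}$, and both $\delta'$ and $\delta''$ vanish on $\cN^k$. For $\phi\in\Pi\cA$ of degree $k$ we have $\|d'\phi\|=\|d''\phi\|$. This follows from \eqref{stokes} if $k<n$, and from $\cN^{n+1}=\star\cN^{n-1}=0$ if $k=n$. The closed quadratic forms of $\Delta'$ and $\Delta''$ thus agree on $\cN^k$, and so do the operators.

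Suppose that $d''f\in\Dom d'$. Applying \eqref{weak} twice shows that $d'f\in\Dom d''$ and $d''d'f=-d'd''f$. Let
\[
E=\operatorname{span}\{L^jf,\ L^jd'f,\ L^jd''f,\ L^jd'd''f:\ j\ge0\}.
\]
This space is invariant under $d'$, $d''$, and $L$. The forms $f$, $d'f$, and $d''f$ are primitive, and $\Lambda d'd''f=-\lambda f$ by \eqref{prim}. Since $[\Lambda,L]$ is a scalar in each degree, $E$ is also invariant under $\Lambda$. Hence $E+JE$ is a nonzero admissible subspace of $\cN$, which is impossible.

If $\lambda=0$ or $k=n$, then $d''f=0$ lies in $\Dom d'$. If $k=n-1$, then $d''f\in\Dom\delta''$ is primitive of degree $n$, and again lies in $\Dom d'$. This proves (a).

If $g$ is as in (b), then \eqref{prim} gives $\Delta''g=-f$. Thus $f+\lambda g$ is harmonic, and $d''f=-\lambda d''g\in\Dom d'$. This contradicts (a).
\end{proof}

By Theorem~\ref{thm:hodge}, such eigenforms $f$ span a dense subspace of $\cN^k$. We record three consequences. Every compact curve is regular. If $V'=V''$, then $(X,\omega)$ is regular, since $d''f\in V''$. Finally, a product of regular manifolds is regular for the sum of the K\"ahler forms, because tensor products of admissible subspaces are admissible.

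\subsection{Changing the K\"ahler Form}

The spaces $V'$ and $V''$ vary with $\omega$, and so do the exponents of their singularities. We therefore work with exact forms, which do not depend on $\omega$. The estimate \eqref{apriori} below follows an idea of Dinh and Nguy\^en \cite{DN}.

\begin{lemma}[Continuity]\label{lem:continuity}
If $(X,\omega_0)$ is regular, then $(X,\omega)$ is regular for every K\"ahler form $\omega$.
\end{lemma}

\begin{proof}
The space $B=\ran d'\cap\ran d''$ is closed, $J$-invariant, and independent of the K\"ahler form. For $0\le k\le n-2$, consider the bounded operator
\[
T_\omega:B^{k+2}\to B^{2n-k},\qquad T_\omega\beta=\omega^{n-k-1}\wedge\beta.
\]
Let $\beta\in B^{k+2}$. Since $\beta$ is $d''$-exact and $J\beta$ is $d''$-closed, we have $Q(\beta)=0$. Write $\beta=\beta_0+\beta_1$, with $\beta_0$ primitive and $\beta_1$ in the range of $L$. Pointwise linear algebra gives $\|\beta_1\|\le C\|T_\omega\beta\|$, and $Q(\beta_0)=-Q(\beta_1)$ gives $\|\beta_0\|\le C\|\beta_1\|$. Therefore
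\begin{equation}\label{apriori}
\|\beta\|\le C\|T_\omega\beta\|
\end{equation}
in the norm of $\omega$, with $C$ depending only on $n$.

Let $E_\lambda$ be the eigenspaces for $\omega_0$. Then $B$ is the closed sum of the spaces $B\cap E_\lambda$ with $\lambda>0$. On such a space, \eqref{formal} gives
\begin{equation}\label{green}
\beta=-\lambda^{-2}d'd''\delta'\delta''\beta.
\end{equation}
Summing over $\lambda$, we can write each $\beta\in B$ as
\begin{equation}\label{potential}
\beta=d'd''g,\qquad g\in\Dom d'',\quad d''g\in\Dom d'.
\end{equation}
This statement no longer refers to $\omega_0$.

Equation \eqref{green} also shows that $B\cap E_\lambda=d'd''E_\lambda$. The restrictions of $d'd''$ to $E_\lambda^k$ and $E_\lambda^{2n-k-2}$ are transposes of each other, up to sign, under the perfect pairing $\int\alpha\wedge\beta$. Hence $B^{k+2}\cap E_\lambda$ and $B^{2n-k}\cap E_\lambda$ have the same dimension. Together with \eqref{apriori}, this shows that $T_{\omega_0}$ is bijective. The estimate \eqref{apriori} is uniform along the segment from $\omega_0$ to $\omega$, and the operators depend continuously on the parameter. By the method of continuity, $T_\omega$ is bijective.

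Suppose now that $(X,\omega)$ is not regular, and take $k$ and $f$ from Lemma~\ref{lem:lowest}. Since $\lambda f=\delta'd'f=\delta''d''f$ with $\lambda>0$, we have $\star f\in B$. By \eqref{weil}, this means that $L^{n-k}f\in B$. Choose $\beta\in B^{k+2}$ with $T_\omega\beta=L^{n-k}f$, and choose $g$ as in \eqref{potential}. After applying $\Pi$, we may assume that $g\in\cN^k$. The form $\beta-Lf$ is primitive, so $\Lambda d'd''g=(n-k)f$. This contradicts Lemma~\ref{lem:lowest}(b).
\end{proof}

\begin{lemma}[Gluing]\label{lem:gluing}
Let $\omega_0$ be a K\"ahler form on $X$, and let $\omega$ be a K\"ahler form defined near a point $o$. Then there is a K\"ahler form $C\omega_0+d'd''u$ on $X$, with $C>0$ and $u$ smooth, that equals $\omega$ near $o$.
\end{lemma}

\begin{proof}
Take a model with origin $o$ and local potentials $\rho$ and $\rho_0$. Subtract affine functions of $y$, so that both potentials and their $y$-gradients vanish at $o$. By Taylor's formula and positivity, both are comparable to $\sum t_j+|y|^2$ on $X$ near $o$. Choose $C$ such that $C\rho_0\ge2\rho$ there.

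For small $\varepsilon>0$, take the regularized maximum \cite{De} of $\rho+\varepsilon$ and $C\rho_0$, chosen to be the ordinary maximum where the arguments differ by at least $\varepsilon/2$. It equals $\rho+\varepsilon$ near $o$ and $C\rho_0$ where $\rho\ge2\varepsilon$. On each facet, its Hessian dominates a convex combination of the two Hessians. Its difference from $C\rho_0$, extended by zero, is the required $u$.
\end{proof}

\subsection{Induction over the Depth}

We say that $\omega$ \emph{satisfies (K)} at a point if the point has a neighborhood with the following property. The spaces $V'$ and $V''$ contain the same forms with compact support in this neighborhood, and for these forms
\begin{equation}\label{energy}
(D'\alpha,D'\beta)=(D''\alpha,D''\beta).
\end{equation}
This property depends only on the germ of $(X,\omega)$. Suppose that it holds at all points of an open set $\Omega$. By a partition of unity, the two statements then hold for all forms with compact support in $\Omega$. In particular, $(X,\omega)$ is regular if and only if (K) holds everywhere.

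\begin{lemma}[Local Regularity]\label{lem:regularity}
Suppose that (K) holds on an open set $\Omega$. Let $w$ be a form of pure type that is locally in $V''$ on $\Omega$, with $D''w=0$. Then $d'w$ and $\delta'w$ are locally in $V'$ and $V''$, and
\[
D''d'w=D''\delta'w=0,\qquad D'D'w=0.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth function with compact support in $\Omega$, and let $\phi\in V'$. By \eqref{energy}, we have $(D'w,D'(\zeta\phi))=0$. Hence
\[
|(\zeta D'w,D'\phi)|=|(D'w,[D',\zeta]\phi)|\le C\|\phi\|.
\]
Since $D'$ is self-adjoint, $\zeta D'w$ lies in $V'$, and thus in $V''$. The forms $d'w$ and $\delta'w$ have different values of $p$, which $D''$ preserves. The equations now follow from \eqref{formal}.
\end{proof}

\begin{lemma}[Vertices]\label{lem:vertex}
Let $Y$ be the compactification of a matroidal fan of dimension $c\ge2$. Let $\omega$ be a K\"ahler form in an ample class that equals $\omega_e$ near $0$. If (K) holds on $Y\setminus\{0\}$, then $(Y,\omega)$ is regular.
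\end{lemma}

\begin{proof}
\emph{Step 1: the noncritical types.} Let $\alpha\in V''$ have type $(p,q)$, and assume that $q\ne c/2$. We claim that $\alpha\in V'$.

We may assume that $\alpha$ is supported near $0$, and we write $\alpha=\alpha_0+\chi w$ as in Lemma~\ref{lem:cone}(b). The approximants of $\alpha_0$ can be taken with support in a small punctured ball. By \eqref{energy}, they form a Cauchy sequence in $V'$, so $\alpha_0\in V'$. If $c$ is even, then $|q-c/2|\ge1$, and hence $w=0$.

Let $c$ be odd. We may assume that $w$ is a single homogeneous field, of order $s\in(\frac12,1)$. By Lemma~\ref{lem:regularity}, each of $d'w$ and $\delta'w$ is either zero or a homogeneous field of order $s-1\in(-\frac12,0)$. Since $|q-c/2|\ge\frac12$, Lemma~\ref{lem:cone}(a) excludes such fields. Thus $d'w=\delta'w=0$ on the punctured cone, and $J(\chi w)$ belongs to $\Dom d_{\max}\cap\Dom\delta_{\max}$. By Lemma~\ref{lem:local}, this form lies in $V''$, which proves the claim.

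Suppose now that $\cN\ne0$, and let $f\in\cN^k$ be an eigenform of type $(p,q)$ as in Lemma~\ref{lem:lowest}. Since $d''f$ lies in $V''$ but not in $V'$, the claim forces $q+1=c/2$. Applying this to $Jf$ gives $p+1=c/2$. Thus $c$ is even, and with $j=c/2-1$ we have
\[
k=c-2,\qquad \cN^k=\cN^{j,j}.
\]

\emph{Step 2: a nonnegative subspace.} We have $\cN^{j+1,j+1}=P\oplus L\cN^{j,j}$, where $P$ consists of the primitive forms. By \eqref{weil}, $Q$ equals $\|\cdot\|^2$ on the first summand and $-\|\cdot\|^2$ on the second. The spaces $\cN^{j,j+2}$ and $\cN^{j+2,j}$ consist of primitive forms, because $\cN^{j-1,j+1}=\cN^{j+1,j-1}=0$. Therefore \eqref{stokes} becomes
\begin{equation}\label{positive}
Q(d'\phi)=\|d''\phi\|^2\quad(\phi\in\Pi\cA^{j,j+1}),\qquad Q(d''\psi)=\|d'\psi\|^2\quad(\psi\in\Pi\cA^{j+1,j}).
\end{equation}

Next, let $\eta\in\cC^{j+1,j+1}$. The form $\Pi\eta$ is $J$-invariant and closed under both differentials. By Lemma~\ref{lem:lowest}(a), the space $\cN^{c+2}=\star\cN^k$ contains no nonzero harmonic form. Hence $L\Pi\eta$ is $d''$-exact, and (M3) gives
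\[
Q(\Pi\eta)=(-1)^{c/2}\int\Pi\eta\wedge\Pi\eta\ge0.
\]
Integration by parts shows that $d'\phi$, $d''\psi$, and $\Pi\eta$ are mutually $Q$-orthogonal. Thus $Q\ge0$ on the space $Z$ of all sums $d'\phi+d''\psi+\Pi\eta$.

\emph{Step 3: construction of the second derivative.} We use a duality argument similar to one of Buchdahl \cite{Bu} for complex surfaces. Write $\gamma\in Z$ as $\gamma_++\gamma_-$, with $\gamma_+\in P$ and $\gamma_-\in L\cN^{j,j}$. By Step 2, we have $\|\gamma_-\|\le\|\gamma_+\|$. The functional $\gamma_+\mapsto(Lf,\gamma_-)$ is therefore well defined and bounded, and it is represented by some $\beta_0\in P$. The form $\beta=\beta_0+Lf$ satisfies
\[
\Lambda\beta=2f,\qquad Q(\beta,\gamma)=0\quad\text{for all }\gamma\in Z.
\]

Since $\beta\in\cN$, we have $Q(\beta,\cdot)=Q(\beta,\Pi\,\cdot)$. Hence $\beta$ is $Q$-orthogonal to $d'\cA^{j,j+1}$, to $d''\cA^{j+1,j}$, and to $\cC^{j+1,j+1}$. By \eqref{weak}, the first two conditions say that $d''\beta=d'\beta=0$. Let $h$ be the $\Delta''$-harmonic part of $J\beta$. By (M2), the harmonic form $\star h$ is cohomologous to some $\eta\in\cC$, so that
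\[
\|h\|^2=\int J\beta\wedge\star h=\int J\beta\wedge\eta=0.
\]
Thus $J\beta$ is $d''$-exact. Equivalently, $\beta=d'\phi$ for some $\phi\in\cN^{j,j+1}\cap\Dom d'$.

Choose $\phi_i\in\Pi\cA^{j,j+1}$ with $\phi_i\to\phi$ and $d'\phi_i\to\beta$. Then $Q(\beta)=\lim Q(\beta,d'\phi_i)=0$, and \eqref{positive} gives $\|d''\phi_i\|^2\to Q(\beta)=0$. It follows that $\phi\in\Dom d''$ and $d''\phi=0$. Since $H^{j,j+1}(Y)=0$, we have $\phi=d''g$ for some $g\in\cN^k$. Now $\Lambda d'd''g=2f$, which contradicts Lemma~\ref{lem:lowest}(b).
\end{proof}

\begin{theorem}[K\"ahler Identities]\label{thm:kahler}
Let $X$ be a compact tropical manifold of any dimension, and let $\omega$ be a K\"ahler form on $X$. Then $V'=V''$, and $\Delta'=\Delta''=:\Delta$ as self-adjoint operators. The operator $\Delta$ commutes with $L$, $\Lambda$, $N$, $N^*$, $J$, and $\star$. These operators preserve $V''$, and on this space
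\[
[\Lambda,d'']=\delta',\qquad[\Lambda,d']=-\delta''.
\]
\end{theorem}

\begin{proof}
We show by induction on $c$ that every germ of a K\"ahler form at the origin of a model $\T^l\times\R^m\times|\Sigma|$ with $\dim\Sigma=c$ satisfies (K).

The compactification $Y$ of $\Sigma$ is regular for some K\"ahler form. For $c\le1$ this follows from Lemma~\ref{lem:lowest}. For $c\ge2$, Lemma~\ref{lem:gluing} provides a K\"ahler form in an ample class that equals $\omega_e$ near $0$. It satisfies (K) away from $0$ by the induction hypothesis, so Lemma~\ref{lem:vertex} applies.

The curve $[-\infty,\infty]$ is regular, and hence so is the product $[-\infty,\infty]^{l+m}\times Y$. This product contains the model as an open subset. By Lemma~\ref{lem:gluing}, the given germ extends to a K\"ahler form on the product. By Lemma~\ref{lem:continuity}, the product is regular for this form. The germ therefore satisfies (K), and the induction is complete.

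It follows that $(X,\omega)$ is regular. This proves all assertions except those on $N$ and $N^*$. Both operators preserve $\cA$ and are skew for the pairing $\int\alpha\wedge\beta$. Their commutation relations with $d'$ and $d''$ thus extend by \eqref{weak} to $\Dom d'\cap\Dom d''$. Both commute with $L$, and hence with $\Lambda$. The finite-dimensional algebra that they generate therefore maps an admissible subspace onto an admissible subspace. On the latter, $N$ and $N^*$ commute with $\Delta$, because they do so on $X^{\rm reg}$.
\end{proof}

\begin{corollary}\label{cor:green}
Let $G$ be the Green operator of $\Delta$.
\begin{itemize}
\item[(a)] Harmonic forms are annihilated by $d'$, $d''$, $\delta'$, and $\delta''$. Their primitive components and their images under $J$ and $N$ are harmonic.
\item[(b)] If $\beta\in L^2$ is $d'$-closed and $d''$-exact, then $\beta=-d'd''\delta'\delta''G^2\beta$.
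\item[(c)] Every function $u\in\Dom\Delta$ has $d'd''u\in L^2$, and $\|d'd''u\|=\|\Delta u\|$.
\end{itemize}
\end{corollary}

\begin{proof}
On each eigenspace, the statements follow from \eqref{formal}. For (b) and (c), we sum over the eigenspaces and use that the operators are closed.
\end{proof}

Part (a) lifts cohomological theorems of the type proved in \cite{AP1} to the level of forms. As in complex geometry, the Lefschetz and monodromy isomorphisms and the Hodge--Riemann relations become statements of pointwise linear algebra on harmonic representatives.

\section{Applications and Examples}\label{sec:applications}

We return to a single Bergman fan with a Euclidean metric. We first read off spectral information from Theorem~\ref{thm:kahler}, and then exhibit a singular form of finite energy.

\subsection{The Spectrum of the Bergman Complex}

Let $\Sigma$ be the Bergman fan of a loopless matroid of rank $c+1\ge3$, and fix any Euclidean inner product on the ambient space. Let $S$ be the intersection of $|\Sigma|$ with the unit sphere. We weight the Riemannian volume of each facet $S\cap\sigma$ by the covolume of the lattice in $\operatorname{span}\sigma$. This is the measure induced by $\omega_e^c/c!$.

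Let $\partial$ be the closure of the exterior derivative on restrictions to $S$ of ordinary smooth forms. The Hodge Laplacian of $S$ is $\partial\partial^*+\partial^*\partial$. It is the Laplacian of the link complex of Lemma~\ref{lem:local} for $p=0$. We write the reduced characteristic polynomial of the matroid as $\sum_j(-1)^jb_j\xi^{c-j}$.

\begin{theorem}[First Eigenvalues]\label{thm:spectrum}
For $1\le j\le c-1$, the smallest eigenvalue of the Hodge Laplacian on exact $j$-forms on $S$ is $j(c-j)$, and its multiplicity is $b_j$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:cone}(a), exact eigenforms with eigenvalue $\mu$ correspond to homogeneous fields $w$ of type $(0,j)$ and order $s=(\mu+(j-c/2)^2)^{1/2}$. The inequality $\mu\le j(c-j)$ is equivalent to $s\le c/2$. Suppose that it holds.

By Lemma~\ref{lem:gluing} and Theorem~\ref{thm:kahler}, we may apply Lemma~\ref{lem:regularity} on a ball that contains the vertex. Since $\delta'w=0$ by type, the form $d'w$ is square integrable near the vertex and is annihilated by $d'$ and $\delta'$. If $d'w\ne0$, then $Jd'w$ is a homogeneous field of type $(j,1)$ whose order satisfies $0<s-1\le c/2-1$. Then $c\ge3$, and by Lemma~\ref{lem:cone}(a) the link has cohomology in degree one. This contradicts (M1). Hence $d'w=0$. By (P), the form $Jw$ lies in $\cF^j(0)$, and so $s=c/2$.

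Conversely, a nonzero constant $(0,j)$-form is primitive and closed under both differentials. By \eqref{prim}, it is a homogeneous field of order $c/2>|j-c/2|$. The eigenspace for $j(c-j)$ is thus isomorphic to $\cF^j(0)$. By \cite{Zh}, this is the degree $j$ part of the projective Orlik--Solomon algebra, which has dimension $b_j>0$.
\end{proof}

The number $j(c-j)$ is the corresponding eigenvalue of the round sphere $S^{c-1}$, which is the extremal case in \cite{GM}. For $c=2$, the link is a metric graph and the bound $\mu\ge1$ is a form of the Hodge index theorem. The analogous spectral formulation for polytopes is used by Shenfeld and van Handel \cite{SvH}. In particular, positivity of the kind expressed by (M3) is also a consequence of the K\"ahler identities.

\subsection{A Two-Dimensional Example}\label{sub:example}

Consider the standard tropical plane in $\R^4/\R(1,1,1,1)$ with the permutation-invariant metric. Its link is the complete graph on four vertices, with equal weights and with edges of length $\theta=\arccos(-\frac13)$. Put $s=\pi/\theta\approx1.644$.

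Choose a cycle of length four. On its edges, let $\phi(\vartheta)=\pm\sin(s\vartheta)$ with alternating signs, and let $\phi=0$ on the other two edges. Then $\phi$ is continuous, and its outgoing derivatives sum to zero at each vertex. It is therefore an eigenfunction with eigenvalue $s^2$, and $d''(r^s\phi)$ is a homogeneous field of order $s$.

By Theorem~\ref{thm:kahler} and Lemma~\ref{lem:regularity}, the form $\chi\,d'd''(r^s\phi)$ belongs to $V'=V''$. Near the vertex, its coefficients are the entries of the Hessian of $r^s\phi$. They are homogeneous of degree $s-2\in(-1,0)$ and do not all vanish. They are thus unbounded, and their gradients are not square integrable on the facets. Hence no Gaffney inequality holds on the energy space. By Theorem~\ref{thm:hodge}, this space is the same whether $d''$ is defined weakly or as the closure from smooth forms.

\section{Conclusion}

We have shown that the Laplacian on superforms yields a full Hodge theory on compact K\"ahler tropical manifolds, including the K\"ahler identities. The analysis takes place in $L^2$, and the example shows that the singularities at the corners cannot be ignored. The proof uses the Hodge--Riemann relations for matroids, in the middle degree of the even-dimensional local fans, and it does not give a new proof of them. In return, the K\"ahler identities determine the first eigenvalue on exact forms of every Bergman complex, in all degrees and for all Euclidean metrics.

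\begin{thebibliography}{99}
\bibitem{AHK} K. Adiprasito, J. Huh, and E. Katz, \emph{Hodge theory for combinatorial geometries}, Ann. of Math. (2), 188 (2018), pp. 381--452.
\bibitem{AP1} O. Amini and M. Piquerez, \emph{Hodge theory for tropical varieties}, arXiv:2007.07826.
\bibitem{AP2} O. Amini and M. Piquerez, \emph{Tropical Feichtner--Yuzvinsky and positivity criterion for fans}, arXiv:2405.05014.
\bibitem{BL} J. Br\"uning and M. Lesch, \emph{Hilbert complexes}, J. Funct. Anal., 108 (1992), pp. 88--132.
\bibitem{BS} J. Br\"uning and R. Seeley, \emph{An index theorem for first order regular singular operators}, Amer. J. Math., 110 (1988), pp. 659--714.
\bibitem{Bu} N. Buchdahl, \emph{On compact K\"ahler surfaces}, Ann. Inst. Fourier, 49 (1999), pp. 287--302.
\bibitem{BGJK} J. I. Burgos Gil, W. Gubler, P. Jell, and K. K\"unnemann, \emph{A comparison of positivity in complex and tropical toric geometry}, Math. Z., 299 (2021), pp. 1199--1255.
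\bibitem{CLD} A. Chambert-Loir and A. Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277.
\bibitem{Ch1} J. Cheeger, \emph{On the Hodge theory of Riemannian pseudomanifolds}, Proc. Sympos. Pure Math., 36 (1980), pp. 91--146.
\bibitem{Ch2} J. Cheeger, \emph{Hodge theory of complex cones}, Ast\'erisque, 101--102 (1983), pp. 118--134.
\bibitem{De} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, Institut Fourier, Grenoble, 2012.
\bibitem{DN} T.-C. Dinh and V.-A. Nguy\^en, \emph{The mixed Hodge--Riemann bilinear relations for compact K\"ahler manifolds}, Geom. Funct. Anal., 16 (2006), pp. 838--849.
\bibitem{El} Yu. Eliyashev, \emph{Hodge theory on tropical curves}, Arnold Math. J., 11 (2025); arXiv:2304.04243.
\bibitem{GM} S. Gallot and D. Meyer, \emph{Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne}, J. Math. Pures Appl., 54 (1975), pp. 259--284.
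\bibitem{IKMZ} I. Itenberg, L. Katzarkov, G. Mikhalkin, and I. Zharkov, \emph{Tropical homology}, Math. Ann., 374 (2019), pp. 963--1006.
\bibitem{JSS} P. Jell, K. Shaw, and J. Smacka, \emph{Superforms, tropical cohomology, and Poincar\'e duality}, Adv. Geom., 19 (2019), pp. 101--130.
\bibitem{La} A. Lagerberg, \emph{Super currents and tropical geometry}, Math. Z., 270 (2012), pp. 1011--1050.
\bibitem{Mi} R. Mikami, \emph{On tropical Hodge theory for tropical varieties}, arXiv:2303.09809.
\bibitem{SvH} Y. Shenfeld and R. van Handel, \emph{The extremals of Minkowski's quadratic inequality}, Duke Math. J., 171 (2022), pp. 957--1027.
\bibitem{Zh} I. Zharkov, \emph{The Orlik--Solomon algebra and the Bergman fan of a matroid}, J. G\"okova Geom. Topol., 7 (2013), pp. 25--31.
\end{thebibliography}

\end{document}
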